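\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{An explicit lower bound for the intersection exponent of three-dimensional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Two independent Brownian paths in $\R^3$, run from the unit sphere to the sphere of radius $r$, are disjoint with probability $r^{-\xi+o(1)}$. Simulations indicate that $\xi\approx0.574$. It has been known since 1998 that $\xi>1/2$, but no explicit number larger than $1/2$ has been available as a lower bound. We prove that $\xi>0.51$. In consequence, the cut points of the Brownian path have Hausdorff dimension less than $1.49$. The proof shows that conditioning one path to avoid the other speeds up its radial motion by a definite amount. It rests on two inequalities for Doob $h$-transforms, valid for an arbitrary compact obstacle. One comes from time reversal and the other from a comparison of eigenvalues.
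\end{abstract}

\section{Introduction}

Let $X=(X_s,s\geq0)$ and $Y=(Y_s,s\geq 0)$ be independent standard Brownian motions in $\R^3$, each issued from the uniform probability measure $\sigma$ on the unit sphere $\Sp$. For $T\geq0$, put $\tau_T=\inf\{s\geq 0:|X_s|=\e^T\}$ and $X^T=\{X_s: s\leq\tau_T\}$, and define the range $Y^T$ in the same way. Set
\[
Z_T=\p(X^T\cap Y^T=\emptyset\,|\,Y).
\]
The {\it intersection exponents} $\xi(1,k)$, whose existence goes back to \cite{BL}, are given by
\begin{equation}\label{def}
\E[Z_T^k]=\e^{-\xi(1,k)T+o(T)},\qquad T\to\infty .
\end{equation}
Maximising over the points of issue leads to the same exponents, since the exit distribution from the ball of radius $2$ has a bounded density. Our concern is $\xi:=\xi(1,1)$, which governs the cut points of Brownian motion and of simple random walk.

\smallskip

The value of $\xi$ is unknown. There is, however, an exact result for the second moment (see \cite{L89,BL,L98}), namely
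\begin{equation}\label{exact}
\xi(1,2)=1 .
\end{equation}
As $\E[Z_T]^2\leq\E[Z_T^2]\leq\E[Z_T]$, this gives $1/2\leq\xi\leq1$. Both inequalities are strict by the strict concavity theorem of Lawler \cite{L98}, which does not supply numerical values for the gaps.

\smallskip

In this article we prove that $\xi>0.51$. To our knowledge, this is the first explicit improvement of the bound $1/2$. At the other end of the interval, Liu \cite{Liu} has recently obtained $\xi<0.9999$, and the range $1/2<\xi\leq0.9999$ is recorded as the state of knowledge in \cite{BH}. The simulations of \cite{Shi} give $\xi/2=0.2872(2)$; see also \cite{LV}. The only facts about intersection exponents that enter our proof are \eqref{def} and \eqref{exact}.

\section{The exponent and cut points}

Here is our main result.

\begin{theorem}[Lower bound for the intersection exponent]\label{main}
In three dimensions, $\xi>0.51$.
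\end{theorem}

A time $s\in(0,1)$ is a {\it cut time} if $X[0,s]\cap X(s,1]=\emptyset$, and $X_s$ is then a {\it cut point}. Lawler \cite{L96a} proved that the cut times and the cut points almost surely have Hausdorff dimensions $1-\xi/2$ and $2-\xi$, respectively. He also proved in \cite{L96b} that, for independent simple random walks $W,W'$ on $\mathbb{Z}^3$ issued from the origin, $\p(W[0,n]\cap W'(0,n]=\emptyset)$ is bounded above and below by constant multiples of $n^{-\xi/2}$. The following is therefore immediate.

\begin{cor}
Almost surely, the cut times of three-dimensional Brownian motion have Hausdorff dimension less than $0.745$, and its cut points have Hausdorff dimension less than $1.49$. Moreover,
\[
\p(W[0,n]\cap W'(0,n]=\emptyset)=o(n^{-0.255}).
\]
\end{cor}

The bound $\xi\geq 1/2$ is the Cauchy--Schwarz inequality. To improve on it, we need a statistic of one path whose behaviour changes when that path is conditioned to avoid the other. We use the clock of the skew-product representation.

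\section{The clock of a conditioned path}\label{clock}

Recall the skew-product representation (see \cite{IM})
\[
X_s=\e^{\rho_u}\Theta_u,\qquad u=\int_0^s|X_r|^{-2}\dd r,
\]
where $\rho$ is a linear Brownian motion with drift $1/2$ and $\Theta$ is an independent Brownian motion on $\Sp$. The total clock
\[
S=\int_0^{\tau_T}|X_r|^{-2}\dd r
\]
is the passage time of $\rho$ from $0$ to $T$. Hence $\E[S]=2T$ and
\begin{equation}\label{free}
\E[\e^{-qS}]=\exp\Big(-T\big(\sqrt{1/4+2q}-1/2\big)\Big),\qquad q\geq0 .
\end{equation}

Now fix $T\geq2$ and a compact set $K\subset\R^3$. For $x$ in the shell $\mathsf{A}_T=\{\e^{-2}<|x|<\e^T\}$, let $h(x)$ be the probability that Brownian motion issued from $x$ leaves $\mathsf{A}_T$ through the outer sphere without having touched $K$. Take $x_0\in\Sp$ with $h(x_0)>0$. The law of the motion issued from $x_0$ and conditioned on this event is a Doob $h$-transform, which we denote by $\p^h$. Define
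\begin{equation}\label{ML}
M=\E^h[S],\qquad \Lambda=\frac T2-\log h(x_0).
\end{equation}
Throughout, $C$ is a finite constant which may vary between lines, but which never depends on $T$, $K$ or $x_0$.

\smallskip

Our first inequality refines Jensen's inequality, to which it reduces when $c=1$.

\begin{theorem}[Laplace transform of the clock]\label{laplace}
For $q>0$ and $c\geq1$, there is a constant $C=C(q,c)$ such that
\[
-\log\E^h[\e^{-qS}]\leq\frac{q}{c}\,M+\frac{(c-1)^2}{2c}\,\Lambda+C .
\]
\end{theorem}

The second inequality bounds $M$ from above. An obstacle need not speed the path up, because it may force it through a long maze. The point is that a maze also makes $\Lambda$ large. For $t\in\R$, put $K_t=\{\theta\in\Sp:\e^t\theta\in K\}$ and
\[
V_t=\min\{2,\lambda_1(\Sp\setminus K_t)\},
\]
where $\lambda_1$ is the lowest Dirichlet eigenvalue of $-\Delta_{\Sp}$, with $\lambda_1(\Sp)=0$ and $\lambda_1(\emptyset)=\infty$. Define
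\[
\varrho(v)=\frac1{\sqrt{v+1/4}}-1+\frac{4v+1}{27},\qquad 0\leq v\leq2,
\]
which decreases from $28/27$ to $0$. Define also
\[
\Psi(M,\Lambda)=M-\sqrt{M\Lambda}+\frac4{27}\frac{\Lambda^{3/2}}{M^{1/2}}\quad\text{ if }M\geq\frac{4\Lambda}9,
\]
and $\Psi(M,\Lambda)=0$ otherwise. We will see from \eqref{Psi} that $\Psi$ is convex and homogeneous of degree one, that it is non-increasing in $\Lambda$, and that $0\leq\partial_M\Psi\leq1$.

\begin{theorem}[Mean of the clock]\label{mean}
There is an absolute constant $C$ such that
\[
\Psi(M,\Lambda)\leq\int_0^T\varrho(V_t)\,\dd t+C .
\]
\end{theorem}

\begin{remark}\rm
Suppose that $K$ confines the path to a circular cone whose cross-section has eigenvalue $v\leq2$, and put $\gamma=\sqrt{v+1/4}$. Then $\Lambda\sim\gamma T$ and $M\sim T/\gamma$. Theorem \ref{mean}, and Theorem \ref{laplace} with the best choice of $c$, are then equalities to leading order in $T$.
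\end{remark}

Several ideas behind these theorems have appeared elsewhere. Cranston and McConnell \cite{CM} bounded conditioned lifetimes by following the path through the level sets of a harmonic function. We use the level sets of the ratio of $h$ to a Green function. The one-dimensional structure attached to this ratio is that of Devyver, Fraas and Pinchover \cite{DFP}, who used it to construct optimal Hardy weights. Theorem \ref{laplace} rescales an occupation density while keeping the current fixed, a symmetry which underlies the variational formulae of \cite{Schroeder,Ruess}. The use of eigenvalues of sections is due to Carleman \cite{Carleman}, and we implement it through an inequality of Laptev and Weidl \cite{LW}.

\section{Spherical sections of the Brownian path}

We will apply the previous section with $K=Y^T$. Conditioning alters the law of $Y$ as well as that of $X$, so we need an estimate on the sections which survives a change of measure. For a probability measure $\Q\ll\p$ on the path of $Y$, write $\Ent(\Q)=\E_\Q[\log(\dd\Q/\dd\p)]$.

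\begin{proposition}[Size of the sections]\label{sections}
Let $K=Y^T$ with $T\geq6$. For every such $\Q$,
\[
\E_\Q\left[\int_0^T\varrho(V_t)\,\dd t\right]\leq0.4084\,T+\frac32\Ent(\Q)+7 .
\]
\end{proposition}

\section{Proof of Theorem \ref{main}}

We take Theorems \ref{laplace} and \ref{mean} and Proposition \ref{sections} for granted in this section. Suppose, for a contradiction, that $\xi\leq0.51$.

\smallskip

Let $\mathcal{A}$ be the event that $X^T$ meets neither $Y^T$ nor the ball $\{|x|\leq\e^{-2}\}$, and put $Z'=\p(\mathcal A\,|\,Y)$. The process $X$ hits this ball with probability $\e^{-2}$. It then returns to $\Sp$ at a point whose density with respect to $\sigma$ is at most $(1+\e^{-2})/(1-\e^{-2})^2<2$. By the strong Markov property,
\[
Z_T/2\leq Z'\leq Z_T .
\]

Set $\Q=\p(\,\cdot\,|\,\mathcal A)$. Under $\Q$, given $Y$ and $X_0$, the process $X$ up to time $\tau_T$ has the law $\p^h$ of Section \ref{clock}, with $K=Y^T$ and $x_0=X_0$. Thus $M$ and $\Lambda$ become random variables. The $Y$-marginal $\Q_Y$ of $\Q$ has density $Z'/\E[Z']$. Put
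\[
m_T=\frac{\E_\Q[M]}T,\qquad A_T=\frac{\E_\Q[\Lambda]}T,\qquad H_T=\frac{\Ent(\Q_Y)}T .
\]
By Jensen's inequality, \eqref{def} and \eqref{exact},
\[
0\leq TH_T=\E_\Q\left[\log\frac{Z'}{\E[Z']}\right]\leq\log\frac{\E[Z'^2]}{\E[Z']^2}=(2\xi-1)T+o(T).
\]
Given $Y$, the point $X_0$ has density $h/Z'$ with respect to $\sigma$ under $\Q$. Relative entropy is non-negative, so $\E_\Q[\log h(X_0)]\geq\E_\Q[\log Z']$. Consequently
\[
\tfrac12\leq A_T\leq\tfrac12+\xi-H_T+o(1).
\]
We will see in \eqref{mass} that $M\leq12\Lambda+C$, so $m_T$ is bounded too. Pass to a sequence $T\to\infty$ along which $(m_T,A_T,H_T)$ converges to $(m,A,H)$, and write $H=0.02-\varepsilon$. Then
\begin{equation}\label{HA}
0\leq\varepsilon\leq0.02,\qquad A\leq0.99+\varepsilon .
\end{equation}

We first bound $m$ from below. Take $q=0.06$. The variable $\p(X^T\cap Y^T=\emptyset\,|\,X)$ has the law of $Z_T$, so the Cauchy--Schwarz inequality, \eqref{exact} and \eqref{free} give
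\[
\E[\mathbf{1}_{\mathcal A}\e^{-qS}]\leq\E[Z_T^2]^{1/2}\,\E[\e^{-2qS}]^{1/2}=\e^{-0.6T+o(T)} .
\]
On the other hand, Theorem \ref{laplace} with $c=12/11$, followed by Jensen's inequality, gives
\[
\E[\mathbf{1}_{\mathcal A}\e^{-qS}]=\p(\mathcal A)\,\E_\Q[\e^{-qS}]\geq\p(\mathcal A)\exp\Big(-0.055\,m_TT-\frac{A_TT}{264}-C\Big).
\]
Therefore $\xi+0.055\,m+A/264\geq0.6$. Together with \eqref{HA}, this yields
\begin{equation}\label{mlow}
m\geq\frac{69}{44}-0.07\,\varepsilon .
\end{equation}

Next, take expectations under $\Q$ in Theorem \ref{mean}. By Proposition \ref{sections}, and the convexity and homogeneity of $\Psi$,
\begin{equation}\label{up}
\Psi(m,A)\leq0.4084+\tfrac32H=0.4384-1.5\,\varepsilon .
\end{equation}
However, $\frac{69}{44}\times0.99=1.5525<1.246^2$, so that
\[
\Psi\Big(\frac{69}{44},0.99\Big)>\frac{69}{44}-1.246+\frac4{27}\cdot\frac{0.99^2}{1.246}>0.4387 .
\]
For $M\leq69/44$ and $\Lambda\geq0.99$ we have $\partial_\Lambda\Psi\geq-\frac12\sqrt{M/\Lambda}\geq-0.63$. Since also $\partial_M\Psi\leq1$, it follows from \eqref{HA} and \eqref{mlow} that
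\[
\Psi(m,A)\geq\Psi\Big(\frac{69}{44}-0.07\varepsilon,\ 0.99+\varepsilon\Big)>0.4387-0.7\,\varepsilon .
\]
This contradicts \eqref{up}.\hfill$\square$

\section{Proof of Theorems \ref{laplace} and \ref{mean}}

Let $D$ be the component of $\mathsf A_T\setminus K$ that contains $x_0$. Let $G$ be the Green function of $-\Delta$ in $D$, so that Brownian motion killed on leaving $D$ has occupation density $2G$. On $D$, define
\[
g=G(x_0,\cdot),\qquad\hat h=\frac h{h(x_0)},\qquad f=\sqrt{g\hat h},\qquad\chi=\frac12\log\frac{\hat h}g,
\]
with $\chi(x_0)=-\infty$. Put $\varpi(\dd y)=|y|^{-2}\dd y$, and let $\mathfrak m$ be the image of the measure $2f^2\varpi$ under $\chi$. The occupation density of $\p^h$ is $2g\hat h$, and so $\mathfrak m(\R)=M$.

\smallskip

Let $\mathbf G$ be the operator on $L^2(D,\varpi)$ with kernel $G$. It is positive and compact, and its inverse is associated with the form $\int|\nabla u|^2\dd y$ on $H^1_0(D)$. Writing $u(\e^t\theta)=\e^{-t/2}\phi(t,\theta)$, we have
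\begin{equation}\label{cyl}
\frac{\int|\nabla u|^2\dd y}{\int u^2\dd\varpi}=\frac{\iint\big((\partial_t\phi)^2+|\nabla_\theta\phi|^2+\frac14\phi^2\big)\dd t\,\dd\sigma}{\iint\phi^2\,\dd t\,\dd\sigma}.
\end{equation}
In particular, $\|\mathbf G\|\leq4$.

\smallskip

Equip $H^1(\R)$ with the squared norm $\int(|\psi|^2+|\psi'|^2)$, for which the reproducing kernel is $\frac12\e^{-|s-s'|}$. Define
\[
J:H^1(\R)\to L^2(D,\varpi),\qquad J\psi=\sqrt2\,f\,\psi(\chi).
\]
Then $J^*J$ has quadratic form $\int|\psi|^2\dd\mathfrak m$, and $JJ^*$ has kernel $f(x)f(y)\e^{-|\chi(x)-\chi(y)|}$. These two operators have the same non-zero eigenvalues.

\begin{lemma}\label{compare}
We have $JJ^*\leq\mathbf G$. Moreover,
\begin{equation}\label{mass}
\sup_{s\in\R}\mathfrak m([s,s+1])\leq12\qquad\text{and}\qquad\mathfrak m(\R\setminus[0,\Lambda])\leq C .
\end{equation}
\end{lemma}

\noindent{\bf Proof.} We use standard facts of classical potential theory, for which see \cite{Doob}. For $s\in\R$, consider
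\[
w_s=\min\{\e^{-s}\hat h,\ \e^sg\}=f\e^{-|\chi-s|}.
\]
This is a positive superharmonic function dominated by a potential, so $w_s=G\nu_s$ for a positive measure $\nu_s$. It is harmonic on the open set $\{\chi<s\}$, which contains $x_0$, and on $\{\chi>s\}$. Hence $\nu_s$ is carried by $\{\chi=s\}$, where $f=\e^sg$. It follows that
\[
\int f\,\dd\nu_s=\e^s\int g\,\dd\nu_s=\e^sw_s(x_0)=1,
\]
and the mutual energy of $\nu_s$ and $\nu_{s'}$ is $\int w_{s'}\,\dd\nu_s=\e^{-|s-s'|}$.

Given a real $u\in L^2(D,\varpi)$, let $\alpha$ be the image under $\chi$ of the finite signed measure $uf\varpi$. Put $\nu=\int\nu_s\,\alpha(\dd s)$. The energy of $\nu$, and the mutual energy of $\nu$ and $u\varpi$, are both equal to
\[
\iint\e^{-|s-s'|}\alpha(\dd s)\alpha(\dd s')=\langle u,JJ^*u\rangle .
\]
The energy of $u\varpi-\nu$ is therefore $\langle u,\mathbf Gu\rangle-\langle u,JJ^*u\rangle$. As energies are non-negative, $JJ^*\leq\mathbf G$.

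In particular $\|J^*J\|\leq4$. The function $\psi=\exp(-\mathrm{dist}(\cdot,[s,s+1]))$ has squared norm $3$, which gives the first bound in \eqref{mass}. On $\{\chi<0\}$ we have $f^2\leq g^2\leq(4\pi|y-x_0|)^{-2}$, and the last function is $\varpi$-integrable over $\R^3$. On $\{\chi>\Lambda\}$ we have $f^2\leq\e^{-2\Lambda}\hat h^2=\e^{-T}h^2\leq\e^{-T}$, while $\varpi(D)\leq4\pi\e^T$. This gives the second bound.\hfill$\square$

\bigskip

\noindent{\bf Proof of Theorem \ref{laplace}:} Put $I=[0,\Lambda]$, $\vartheta=(c^2-1)/2$ and
\[
O=\int|\nabla\chi(X_r)|^2\,\mathbf 1_I(\chi(X_r))\,\dd r,
\]
where the integral runs over the lifetime of the path. We will tilt $\p^h$ by $\e^{-\vartheta O}$.

\smallskip

Under the $h$-transform issued from $y\neq x_0$, the process $\e^{-2\chi(X)}=(g/\hat h)(X)$ is a positive continuous local martingale. It tends to zero at the lifetime, because the path ends on the outer sphere at a point outside $K$. Hence $\chi(X)$, run with the clock $\int|\nabla\chi(X_r)|^2\dd r$, is a linear Brownian motion with unit drift, defined for all time. In the same way, under the $g$-transform, which is Brownian motion in $D$ conditioned to end at $x_0$, the process $\chi(X)$ is a time change of Brownian motion with drift $-1$. The expectations of $\e^{-\vartheta O}$ under these two laws are therefore $\varphi(\chi(y))$ and $\varphi(\Lambda-\chi(y))$, where $\varphi$ is the bounded positive solution of
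\[
\tfrac12\varphi''+\varphi'=\vartheta\mathbf 1_I\varphi,\qquad\varphi(+\infty)=1 .
\]
On $(-\infty,0]$, the function $\varphi$ equals a constant $z$. Applying the strong Markov property when $\chi(X)$ first reaches $0$, we see that $z=\E^h[\e^{-\vartheta O}]$.

\smallskip

The function $p=1+\varphi'/\varphi$ equals $1$ on $(-\infty,0]$ and solves $p'=1+(c^2-1)\mathbf 1_I-p^2$. Thus $1\leq p\leq c$, and
\begin{equation}\label{ric}
c-p(s)\leq(c-1)\e^{-2s}\ \text{ on }I,\qquad p(s)-1\leq(c-1)\e^{-2(s-\Lambda)}\ \text{ for }s\geq\Lambda .
\end{equation}
In particular,
\begin{equation}\label{z}
-\log z=\int_\R(p-1)\,\dd s\leq(c-1)\Lambda+C .
\end{equation}
The functions $\e^s\varphi(s)$ and $\e^{-s}\varphi(\Lambda-s)$ both solve $\psi''=(1+2\vartheta\mathbf 1_I)\psi$. Their Wronskian is constant, and letting $s\to\infty$ shows that it is $2z$. In other words,
\[
k(s):=\frac{\varphi(s)\varphi(\Lambda-s)}z=\frac2{p(s)+p(\Lambda-s)}\in\Big[\frac1c,1\Big].
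\]
By \eqref{ric}, we have $k(s)\leq c^{-1}+C(\e^{-2s}+\e^{-2(\Lambda-s)})$ on $I$.

\smallskip

Let $\widetilde\p=z^{-1}\e^{-\vartheta O}\,\p^h$. To compute $\widetilde\E[S]$, we split the path at the running time in the integral that defines $S$. Given the position $y$ at that time, the future is the $h$-transform issued from $y$. The past is an independent Brownian motion in $D$ conditioned to go from $x_0$ to $y$, and its time reversal is the $g$-transform issued from $y$; see \cite{Naga} and \cite[Chapter 5]{CZ}. Using \eqref{mass} in the last step, we get
\[
\widetilde\E[S]=\frac1z\int_D2g\hat h\,\varphi(\chi)\varphi(\Lambda-\chi)\,\dd\varpi=\int k\,\dd\mathfrak m\leq\frac Mc+C .
\]
The same splitting applies to linear Brownian motion with unit drift, whose occupation density to the right of its starting point is $1$. It gives $\widetilde\E[O]=\int_Ik\,\dd s\geq\Lambda/c$. Finally, by Jensen's inequality and \eqref{z},
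\begin{align*}
-\log\E^h[\e^{-qS}]&=-\log z-\log\widetilde\E[\e^{\vartheta O-qS}]\\
&\leq(c-1)\Lambda-\frac{c^2-1}{2c}\Lambda+\frac qcM+C,
\end{align*}
which is the assertion.\hfill$\square$

\bigskip

\noindent{\bf Proof of Theorem \ref{mean}:} Define $F(0)=0$ and
\[
F(x)=x\Big(1-\frac4{9x}\Big)_+^{3/2},\qquad x>0 .
\]
When $y=4/(9x)\leq1$ we have $F'(x)=(1-y)^{1/2}(1+y/2)$. So $F$ is convex and $0\leq F'\leq1$. The elementary integral
\[
\int_{-a}^a\frac{(a^2-\omega^2)^{3/2}}{\gamma^2+\omega^2}\,\dd\omega=\pi\Big(\frac{(a^2+\gamma^2)^{3/2}}\gamma-\gamma^2-\frac{3a^2}2\Big),
\]
taken with $a^2=9/4-\gamma^2$, shows that
\begin{equation}\label{Psi}
\varrho(v)=\frac1\pi\int_\R F\Big(\frac1{v+\frac14+\omega^2}\Big)\dd\omega,\qquad
\Psi(M,\Lambda)=\frac\Lambda\pi\int_\R F\Big(\frac{M}{\Lambda(1+\omega^2)}\Big)\dd\omega .
\end{equation}
The properties of $\Psi$ listed in Section \ref{clock} follow from the second formula. We will prove that
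\begin{equation}\label{two}
\Psi(M,\Lambda)-C\leq2\Tr F(\mathbf G)\leq\int_0^T\varrho(V_t)\,\dd t+C .
\end{equation}

We begin with the lower bound. Let $\mathcal H$ be the space of periodic $H^1$ functions on $I=[0,\Lambda]$, with squared norm $\int_I(|\psi|^2+|\psi'|^2)$. Let $B$ be the positive compact operator on $\mathcal H$ with form $\int_I|\psi|^2\dd\mathfrak m$. Since $\Lambda\geq1$, we have $|\psi(0)|^2\leq2\|\psi\|_{\mathcal H}^2$. Extending $\psi$ to $\R$ by decaying exponentials therefore multiplies its squared norm by at most $5$, and so $\|B\|\leq5\|J^*J\|\leq20$.

On the subspace $\{\psi(0)=0\}$ of $\mathcal H$, which has codimension one, extension by zero is an isometry into $H^1(\R)$. By the min--max principle and Lemma \ref{compare}, the $j$-th largest eigenvalue of $\mathbf G$ is at least the $(j+1)$-th largest eigenvalue of $B$. Hence $\Tr F(\mathbf G)\geq\Tr F(B)-20$.

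Put $M'=\mathfrak m(I)$ and $\omega_n=2\pi n/\Lambda$. In the orthonormal basis of $\mathcal H$ formed by multiples of $\e^{\mathrm i\omega_ns}$, $n\in\mathbb Z$, the diagonal entries of $B$ are $M'/(\Lambda(1+\omega_n^2))\leq20$. As $F$ is convex and non-decreasing,
\[
\Tr F(B)\geq\sum_{n\in\mathbb Z}F\Big(\frac{M'}{\Lambda(1+\omega_n^2)}\Big)\geq\frac12\Psi(M',\Lambda)-20 .
\]
We have $M'\geq M-C$ by \eqref{mass}, and $\partial_M\Psi\leq1$. The lower bound in \eqref{two} follows.

\smallskip

For the upper bound we use the following theorem of Laptev and Weidl \cite{LW}. Let $t\mapsto W_t$ be a measurable family of non-negative trace class operators on a separable Hilbert space, and let $\beta\geq3/2$. Then
\begin{equation}\label{LT}
\Tr\Big(-\frac{\dd^2}{\dd t^2}-W\Big)_-^\beta\leq\frac1{2\pi}\iint_{\R^2}\Tr(W_t-\omega^2)_+^\beta\,\dd\omega\,\dd t,
\end{equation}
provided that $\int(\Tr W_t)^{\beta+1/2}\dd t<\infty$.

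Let $\Delta_t$ be the Dirichlet Laplacian of $\Sp\setminus K_t$. For $t\in(-2,T)$, take $W_t=(2+\Delta_t)_+$, extended by zero to $L^2(\sigma)$, and take $W_t=0$ for all other $t$. This family is measurable, because the killed heat kernels are lower semicontinuous in $t$. The second eigenvalue of $-\Delta_t$ is at least that of the whole sphere, which is $2$. So $W_t$ has rank at most one, and its trace is $2-V_t$ on $(-2,T)$.

Let $E_j\geq1/4$ be the eigenvalues of $\mathbf G^{-1}$. For $u\in C_c^\infty(D)$, the numerator on the right of \eqref{cyl} dominates the form of $-\dd^2/\dd t^2-W+9/4$. Thus the min--max principle and \eqref{LT} give
\[
\sum_j\Big(\frac94-E_j\Big)_+^\beta\leq\frac1{2\pi}\int_{-2}^T\!\int_\R\Big(\frac94-\Big(V_t+\frac14+\omega^2\Big)\Big)_+^\beta\dd\omega\,\dd t,\qquad\beta\geq\frac32 .
\]
For $\lambda>0$, we have the expansion
\[
F(1/\lambda)=\sum_{n\geq0}(4/9)^{n+5/2}\,(9/4-\lambda)_+^{n+3/2},
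\]
whose coefficients are positive. Summing the preceding inequalities and using \eqref{Psi}, we get $2\Tr F(\mathbf G)\leq\int_{-2}^T\varrho(V_t)\,\dd t$. Since $\varrho$ is bounded, this completes the proof of \eqref{two}.\hfill$\square$

\section{Proof of Proposition \ref{sections}}

Let $P_l$ be the Legendre polynomials. For a probability measure $\mu$ on $\Sp$, define
\[
p_l(\mu)=\iint P_l(\theta\cdot\theta')\,\mu(\dd\theta)\mu(\dd\theta'),\qquad
\mathcal E(\mu)=\sum_{l\geq1}\frac{2l+1}{l(l+1)-2/7}\,p_l(\mu).
\]
By the addition theorem, $(2l+1)p_l(\mu)$ is the sum of the squared coefficients of $\mu$ against the $\sigma$-orthonormal spherical harmonics of degree $l$.

\smallskip

Suppose that $\mu$ is carried by $K_t$. Take $\phi\in C_c^\infty(\Sp\setminus K_t)$ with $\int\phi^2\dd\sigma=1$. Put $v=\int|\nabla\phi|^2\dd\sigma$, and let $a$ be the variance of $\phi$ under $\sigma$, so that $0\leq a\leq v/2$. Expanding $\int\phi\,\dd\mu=0$ in spherical harmonics and applying the Cauchy--Schwarz inequality, we obtain
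\[
1-a=\Big(\int\phi\,\dd\sigma\Big)^2\leq\mathcal E(\mu)\Big(v-\frac{2a}7\Big).
\]
The ratio $(1-a)/(v-2a/7)$ is monotone in $a\in[0,v/2]$, and so
\[
\mathcal E(\mu)\geq\min\Big\{\frac1v,\ \frac76\Big(\frac1v-\frac12\Big)\Big\}.
\]
If $V_t<2$, we let $v$ decrease to $V_t$ and apply \eqref{A1} of the Appendix. This gives
\begin{equation}\label{point}
2\varrho(V_t)\leq\log\big(1+0.416\,\mathcal E(\mu)\big),
\end{equation}
which also holds when $V_t=2$, since $\varrho(2)=0$.

\smallskip

Next we choose $\mu$. In the rest of this section, $(\rho,\Theta)$ is the skew-product representation of $Y$. Fix $t\in[0,T-3]$ and consider $\rho$ between its first passage times at $t$ and at $t+3$. Let $L$ be the local time, normalised as an occupation density, that it accumulates at level $t$ during this period. Let $(\eta_y,\,y<L)$ be the inverse local time. Define $\mu_t$ to be the image of the probability measure
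\[
(6u^2-6u+2)\,\dd u\quad\text{on }(0,1)
\]
under the map $u\mapsto\Theta_{\eta_{uL}}$. Then $\mu_t$ is carried by $K_t$.

The inverse local time, measured from the first passage at $t$, is a killed subordinator. Its Laplace exponent at $q$ is the reciprocal of the $q$-resolvent density, at $(t,t)$, of $\rho$ killed at $t+3$. That density is $(1-\e^{-6\kappa})/\kappa$, where $\kappa=\sqrt{2q+1/4}$. At $q=l(l+1)/2$, the exponent therefore takes the value
\[
\Phi_l=\frac{l+1/2}{1-\e^{-3(2l+1)}} .
\]
In particular, $L$ is exponential with rate $\Phi_0$, and it is independent of the subordinator without killing. Recall also that $\Theta$ is independent of $\rho$ and that $\E[P_l(\Theta_u\cdot\Theta_{u'})]=\e^{-l(l+1)|u-u'|/2}$.

Let $U,U'$ be independent variables with density $6u^2-6u+2$, independent of $Y$. The facts just listed give
\[
\E[p_l(\mu_t)]=\E\big[\e^{-(\Phi_l-\Phi_0)L|U-U'|}\big]=N(\Phi_l/\Phi_0),
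\]
where
\begin{equation}\label{N}
N(r)=\E\left[\frac1{1+(r-1)|U-U'|}\right],\qquad r\geq1 .
\end{equation}
The function $N$ is decreasing, and $\Phi_l/\Phi_0\geq0.95(2l+1)$ because $\e^{-3}<0.05$. Hence \eqref{A2} of the Appendix shows that
\begin{equation}\label{first}
\E[\mathcal E(\mu_t)]\leq3.036 .
\end{equation}

It remains to change measure. Put $n=\lfloor T/3\rfloor-1$ and fix $s\in[0,3)$. The functional $\mathcal E$ is invariant under rotations. By the strong Markov property, the variables $\mathcal E(\mu_{s+3j})$, $0\leq j<n$, are therefore independent under $\p$. For any variable $\Pi\geq1$, Jensen's inequality gives $\E_\Q[\log\Pi]\leq\Ent(\Q)+\log\E[\Pi]$. We apply this to the product of the variables $1+0.416\,\mathcal E(\mu_{s+3j})$. By \eqref{point} and \eqref{first},
\[
2\,\E_\Q\Big[\sum_{j=0}^{n-1}\varrho(V_{s+3j})\Big]\leq\Ent(\Q)+n\log(1+0.416\times3.036)\leq\Ent(\Q)+0.8168\,n .
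\]
Integrate over $s\in[0,3)$. The remaining interval $[3n,T]$ has length less than $6$ and $\varrho\leq28/27$, so the proposition follows.\hfill$\square$

\section{Concluding remarks}

The value of $\xi$ remains unknown, and Theorem \ref{main} covers a little more than an eighth of the distance from $1/2$ to the numerical estimate. Theorems \ref{laplace} and \ref{mean} cannot be improved, to leading order, for cones. Apart from \eqref{exact}, the Brownian nature of the obstacle enters only through the first moment \eqref{first}, and finer information on the law of $V_t$ would raise the bound with no other change to the argument. We expect that a larger gain would come from using the three-dimensional capacity of the path in place of its spherical sections.

\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix: Two numerical inequalities}

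The first inequality is
\begin{equation}\label{A1}
2\varrho(v)\leq\log\Big(1+0.416\min\Big\{\frac1v,\ \frac76\Big(\frac1v-\frac12\Big)\Big\}\Big),\qquad0<v\leq2 .
\end{equation}
Put $w=1/(v+1/4)\in[4/9,4)$. The minimum equals $1/v$ precisely when $w\geq28/15$, and $0.416\times7/6>0.485$. It therefore suffices to show that
\[
d(w)=\log\frac{a+bw}{4-w}-2\sqrt w+2-\frac8{27w}
\]
is non-negative in the following two cases:
\begin{itemize}
\item[(i)] $(a,b)=(4,\,0.664)$ and $28/15\leq w<4$;
\item[(ii)] $(a,b)=(3.03,\,1.1825)$ and $4/9\leq w\leq28/15$.
\end{itemize}
We have
\[
w^3d''(w)=w^3\Big[\frac1{(4-w)^2}-\frac1{(w+a/b)^2}\Big]+\frac{w^{3/2}}2-\frac{16}{27}.
\]
The bracket is increasing, and it is positive for $w\geq1$ because $a/b>2$. The whole expression is negative wherever the bracket is negative, and it is increasing thereafter. It is positive at $w=3/2$. So $d$ is concave up to some point $w_*<3/2$ and convex beyond it.

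In case (i), $d(100/49)>0.003$ and $0<d'(100/49)<0.006$. The tangent at this point is thus positive on $[28/15,4)$, and so is $d$. In case (ii), $d(5/3)>0.002$ and $-0.003<d'(5/3)<0$, so the tangent shows that $d>0$ on $[w_*,28/15]$. As $d(4/9)=0$, concavity gives $d\geq0$ on $[4/9,w_*]$. This proves \eqref{A1}.

\bigskip

The second inequality concerns the function $N$ of \eqref{N}. It reads
\begin{equation}\label{A2}
\sum_{l\geq1}\frac{2l+1}{l(l+1)-2/7}\,N\big(0.95(2l+1)\big)<3.036 .
\end{equation}
The density of $|U-U'|$ on $(0,1)$ is $\frac45(3-10v+15v^2-5v^3-3v^5)$. Write
\[
I_k=\int_0^1\frac{v^k\,\dd v}{1+(r-1)v},\quad\text{so that}\quad I_0=\frac{\log r}{r-1}\quad\text{and}\quad I_k=\frac{1/k-I_{k-1}}{r-1}.
\]
Then
\begin{align*}
N(r)&=\tfrac45(3I_0-10I_1+15I_2-5I_3-3I_5),\\
\int_r^\infty N(x)\frac{\dd x}x&=\tfrac{12}5I_0-\tfrac{14}5I_1+\tfrac{32}{15}I_2+\tfrac35I_3+\tfrac{12}{25}I_4 .
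\end{align*}
For the second identity, note that
\[
\int_r^\infty\frac{\dd x}{x(1+(x-1)v)}=\frac1{1-v}\log\frac{1+(r-1)v}{rv},
\]
and integrate by parts in $v$. These formulae give
\begin{gather*}
N(2.85)<0.6379,\quad N(4.75)<0.4976,\quad N(6.65)<0.4180,\quad N(8.55)<0.3650,\\
\int_{9.5}^\infty N(x)\frac{\dd x}x<0.5297 .
\end{gather*}
The first four coefficients in \eqref{A2} are $7/4$, $7/8$, $49/82$ and $21/46$, so the first four terms sum to less than $1.9682$.

For $l\geq5$, put $y=l+1/2$. The coefficient is then $2y/(y^2-15/28)\leq2/y+1.1/y^3$. The functions $N(1.9y)/y$ and $y^{-3}$ are convex, so their values at $y$ are at most their integrals over $[y-\frac12,y+\frac12]$. The remaining terms therefore sum to at most
\[
2\int_{9.5}^\infty N(x)\frac{\dd x}x+1.1\,N(8.55)\int_5^\infty\frac{\dd y}{y^3}<1.0594+0.0081 .
\]
The total is less than $3.0357$, which proves \eqref{A2}.

\end{document}
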